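\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SD}{\mathcal{D}}
\newcommand{\SM}{\mathcal{M}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\SR}{\mathcal{R}}
\newcommand{\SC}{\mathcal{C}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Id}{\operatorname{Id}}
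\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Frac}{\operatorname{Frac}}

\begin{document}

\title{Microflexibility and local integrability of isometric immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth Riemannian $n$-manifold embeds locally, smoothly and isometrically into $\R^{n(n+1)/2+1}$. This is one more than the Janet--Cartan dimension, so it is optimal up to one. We also prove that, in every dimension above $n(n+1)/2$, the linearised isometry equation at a generic map has a differential right inverse.

The main tool is a criterion for inverting the linearisation of an underdetermined system on an open set of jets. It carries over to partial differential equations the idea of microregularity, which del Pino and Shin introduced for horizontal curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context of the problem}

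A differential equation with more unknowns than constraints is expected to have two properties:
\begin{itemize}
\item \textbf{Local integrability}: suitable formal solutions give rise to local solutions.
\item \textbf{Microflexibility}: given a compact family of solutions near a compact set, any deformation of it near a compact subset extends for a short time.
\end{itemize}
They are the local input of Gromov's approach to the $h$-principle \cite{Gr86}. Microflexibility can fail even for curves tangent to a bracket-generating distribution, because of singular curves. Del Pino and Shin \cite{dPS} showed that, for analytic distributions, both properties hold after a small set of jets of high order is discarded. They called the remaining jets microregular. Bhowmick \cite{Bh} then treated smooth distributions of constant growth by inverting the linearised equation.

We carry out this programme for the model underdetermined system in several variables. Let $(M,g)$ be a smooth (always $C^\infty$) Riemannian $n$-manifold and put $s_n=n(n+1)/2$. A map $f:M\to\R^q$, with partial derivatives $f_i$, is isometric if
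\[ \SD(f)_{ij}:=f_i\cdot f_j=g_{ij}. \]
These are $s_n$ equations in $q$ unknowns. Here local integrability is the classical local isometric embedding problem, and the following is known:
\begin{itemize}
\item If $q<s_n$, a generic metric has no smooth local isometric immersion \cite{GR}.
\item If $g$ is analytic, $q=s_n$ suffices, by Janet and Cartan \cite{Ja,Ca}.
\item If $g$ is smooth, $q=s_n+n$ suffices, by Gromov--Rokhlin and Greene \cite{GR,Gre}. For $n=2$, Poznyak \cite{Po} lowered this to $q=4$.
\item For smooth $g$ and $q=s_n$ there are results in low dimensions under hypotheses on the curvature; see \cite{BGY,HH}.
\end{itemize}
We know of no bound below $s_n+n-1$ that is valid for all smooth metrics. Gromov has proposed that the flexible theory should extend to the whole underdetermined range $q>s_n$ \cite[Section 2.3.8]{Gr86}, \cite{Gr17}.

\subsection{Adjusting the notion of freeness}

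The linearisation of $\SD$ at $f$ is
\[ (L_fu)_{ij}=f_i\cdot\partial_ju+f_j\cdot\partial_iu. \]
Nash \cite{Na} inverted it algebraically when $f$ is free, that is, when the vectors $f_i,f_{ij}$ are independent. This requires $q\geq s_n+n$. To go lower, we allow the inverse to involve any number of derivatives.

\begin{definition}\label{def:micro}
An infinite jet of a map $M\to\R^q$ is \textbf{microregular} if, for some $m$, its $m$-jet has a neighbourhood $U\subset J^m(M,\R^q)$ with the following property. There is a linear differential operator $G_f$, whose coefficients are smooth functions of a finite jet of $f$ defined over $U$, such that $L_fG_f=\Id$ wherever $j^mf\in U$.

A map is microregular if all its jets are.
\end{definition}

In Gromov's terminology, $\SD$ is infinitesimally invertible over $U$.

\subsection{Statement of the main results}

\begin{theorem}\label{thm:main}
Every point of a smooth Riemannian $n$-manifold has a neighbourhood that admits a smooth isometric embedding into $\R^{s_n+1}$.
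\end{theorem}

No assumption is made on the curvature. For instance, $3$-manifolds embed locally in $\R^7$ and $4$-manifolds in $\R^{11}$. More precisely:

\begin{theorem}\label{thm:sheaf}
Let $(M,g)$ be a smooth Riemannian $n$-manifold and let $q>s_n$. Microregular isometric immersions into $\R^q$ exist near every point of $M$, and they form a microflexible sheaf.
\end{theorem}

Microregularity is also a generic property of global maps:

\begin{theorem}\label{thm:generic}
Let $M$ be a closed $n$-manifold and let $q>s_n$. Microregular maps are open and dense in $C^\infty(M,\R^q)$. If $f$ is one of them, every metric sufficiently close to $\SD(f)$ is induced by a map close to $f$.
\end{theorem}

The closest earlier result that we know is De Leo's proof \cite{DL} of a conjecture of Gromov. It gives generic infinitesimal invertibility when $q$ is below $s_n+n$ by an amount of order $\sqrt n$.

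\begin{remark}
We say nothing about $q=s_n$, nor about global embeddings of a prescribed metric. Our proof gives no bound on the order of $G_f$.
\end{remark}

\section{Setup and overview of the proof}\label{sec:setup}

We assume that $n\geq2$, the case $n=1$ being elementary. Repeated upper and lower indices are summed.

\subsection{Notation: differential rings}

All rings of coefficients are commutative $\Q$-algebras. A \textbf{differential ring} carries commuting derivations $\partial_1,\dots,\partial_n$. We write $R[\partial]$ for its ring of linear differential operators, $k(\fp)$ for the residue field at a prime $\fp$, and $dy=(\partial_1y,\dots,\partial_ny)$.

We use two standard facts \cite{Ko}. Minimal primes over a differential ideal are differential. In a finitely generated differential $\Q$-algebra, ascending chains of differential primes stabilise (Ritt--Raudenbush).

\subsection{The two obstructions}

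Let $P$ be a matrix over $R[\partial]$ with $p$ columns, whose rows $P_l$ have order at most $d_l$. In applications it is the adjoint of a linearisation. Let $P(\xi)$ be its symbol, obtained by keeping the part of order $d_l$ of each row. Let $\fd\subset R[\xi_1,\dots,\xi_n]$ be the ideal generated by the $p\times p$ minors of $P(\xi)$.

\begin{definition}
Let $R\to K$ be a differential homomorphism to a field.
\begin{itemize}
\item A \textbf{singular multiplier} is a non-zero $\sigma\in K^p$ with $P\sigma=0$.
\item A \textbf{characteristic phase} is an element $\varphi\in K$ such that $d\varphi\neq0$ and $P(d\varphi)$ has rank less than $p$.
\end{itemize}
\end{definition}

For horizontal curves there are no characteristic phases, and singular multipliers are the cotangent lifts of singular curves studied in \cite{dPS}. In several variables, the two notions together account for all obstructions:

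\begin{theorem}\label{thm:criterion}
Let $R$ be a finitely generated differential $\Q$-algebra and $\fq\subset R$ a differential prime. Suppose that no differential field extension of $k(\fq)$ carries a singular multiplier or a characteristic phase. Then there are $\delta\in R\setminus\fq$ and a matrix $Q$ over $R[\partial]$ such that
\[ QP=\delta\cdot\Id. \]
\end{theorem}

The identity holds over $R$, and not just modulo $\fq$. This matters because invertibility is not an open condition: the operator $1-\varepsilon\partial$ is invertible for $\varepsilon=0$, but it kills $e^{x/\varepsilon}$ otherwise.

\subsection{The implicit function theorem}

The only hard analysis we need is Gromov's version of Nash's theorem.

\begin{proposition}[{\cite[Section 2.3.2]{Gr86}}]\label{prop:Nash}
Let $\SR\subset J^m(M,\R^q)$ be an open set over which $L_f$ has a right inverse as in Definition \ref{def:micro}. Then $\SD$ is an open map, for the fine $C^\infty$-topologies, on the smooth maps with $j^mf\in\SR$. For each smooth $g$, the solutions of $\SD(f)=g$ with $j^mf\in\SR$ form a microflexible sheaf.
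\end{proposition}

Right inverses $G^i_f$ over finitely many sets $U_i$ can be patched by the formula $e\mapsto\sum G^i_f(\chi_i(j^mf)e)$, where $(\chi_i)$ is a partition of unity on $\bigcup U_i$. Hence the Proposition applies to compact families of microregular maps. This gives the microflexibility in Theorem \ref{thm:sheaf} and the last claim of Theorem \ref{thm:generic}.

If the first $s_n+1$ components of a map form a microregular map, the whole map is microregular. We therefore take $q=s_n+1$ from now on.

\subsection{Outline of the argument}

After rescaling, every metric is close to the flat one. It is therefore enough to find one microregular formal immersion of flat space. In Section \ref{sec:local} we check the hypotheses of Theorem \ref{thm:criterion} for the generic flat immersion, by computing a second variation.

If the conclusion of Theorem \ref{thm:criterion} fails, then $\fq$ is a limit of operators that have characteristic submanifolds, coisotropic characteristic varieties, or finite-dimensional spaces of solutions. Each of these leaves an obstruction in the limit. The difficulty is that jet space has infinite dimension, so the limit need not be attained along an arc. We use valuations instead (Sections \ref{sec:val} and \ref{sec:symp}), and conclude in Section \ref{sec:invert}. Section \ref{sec:Thom} proves Theorem \ref{thm:generic}.

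Several ingredients are borrowed. Inverting underdetermined operators by differential operators, and removing denominators across non-characteristic hypersurfaces, are ideas of Gromov \cite[Section 2.3.8]{Gr86}. The involutivity of characteristic varieties is due to Sato--Kawai--Kashiwara and Gabber \cite{SKK,Ga}. The counting in Lemma \ref{lem:Levi} is that of Levi's lemma (see \cite{Ko}), and the lattices in Lemma \ref{lem:connection} are familiar from the local theory of irregular connections. The symbol used in Section \ref{sec:local} was studied in \cite{BGY} for $q=s_n$.

\section{Recollections of valuation theory}\label{sec:val}

All absolute values are non-archimedean and trivial on $\Q$. The letter $C$ denotes a complete algebraically closed field with a non-trivial real absolute value, and $\OO_C$ is its valuation ring.

\begin{lemma}\label{lem:rankone}
Let $A$ be a local domain and $\Sigma\not\subset\{0\}$ a finite subset of its maximal ideal. There is a homomorphism $\beta:A\to\OO_C$, for some $C$, with $0<\max_{f\in\Sigma}|\beta(f)|<1$. In particular, $\ker\beta$ is not the maximal ideal.
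\end{lemma}
\begin{proof}
Choose a valuation ring $\OO$ dominating $A$, and $t\in\Sigma$ generating $\Sigma\OO$. The primes $\bigcap_jt^j\OO\subsetneq\sqrt{t\OO}$ are consecutive. Dividing by the first and localising at the second gives a valuation ring of rank one, in which $t$ is a non-zero non-unit. Pass to the completed algebraic closure of its fraction field.
\end{proof}

\begin{lemma}\label{lem:derivation}
Let $\theta$ be a derivation of a valued field $F$ with $|\theta a|\leq|a|$ for all $a$. Then the same inequality holds on $\overline F$, for any extension of the absolute value.
\end{lemma}
\begin{proof}
The valuation ring of the strict henselisation $F'$ of $F$ is a union of localisations of rings $\OO_F[y]$, where $y$ is a root of a monic $\pi\in\OO_F[X]$ with $|\pi'(y)|=1$. Differentiating $\pi(y)=0$ shows that $\theta$ preserves it. Since $F'$ has the same values as $F$, the inequality holds on $F'$.

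The residue characteristic is zero, so every finite extension of $F'$ is a tower of totally ramified extensions generated by radicals $y=a^{1/l}$. At each stage $1,y,\dots,y^{l-1}$ is an orthogonal basis, and $\theta y/y=\theta a/(la)$. The inequality therefore persists.
\end{proof}

The next Lemma is a Cauchy estimate on a possibly singular variety. Let $\T=C\langle w_1,\dots,w_r\rangle$ be the Tate algebra, with its Gauss norm $\|\cdot\|$.

\begin{lemma}\label{lem:Cauchy}
Let $\fl\subset\T$ be a prime, $F=\Frac(\T/\fl)$, and $\SN\subset F^r$ the span of the gradients of elements of $\fl$. There is an absolute value on $F$, extending that of $C$, such that for every $\phi\in\T$:
\begin{itemize}
\item $|\phi|\leq\|\phi\|$;
\item the gradient of $\phi$ is at distance at most $|\phi|$ from $\SN$, in the maximum norm.
\end{itemize}
\end{lemma}
\begin{proof}
By Noether normalisation \cite[6.1.2]{BGR} there are $t_1,\dots,t_e\in\T$, of norm $1$, such that $C\langle t\rangle\to\T/\fl$ is finite and injective. Extend the Gauss norm of $C\langle t\rangle$ to $F$. Power-bounded elements of $\T/\fl$ are integral over $\OO_C\langle t\rangle$ \cite[6.3.4]{BGR}, which gives the first claim.

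Let $c\in F^r$ annihilate $\SN$. Then $\theta=\sum c_j\,\partial/\partial w_j$ induces a derivation of $F$, and $|\theta t_i|\leq|c|$. It equals $\sum(\theta t_i)\,\partial/\partial t_i$, since the two agree on $C\langle t\rangle$. By Lemma \ref{lem:derivation}, $|\theta\phi|\leq|c||\phi|$. So the gradient of $\phi$, as a functional on the annihilator of $\SN$, has norm at most $|\phi|$. This functional extends to $F^r$ with the same norm, because a saturated submodule of $\OO_F^r$ is a direct summand. The extension differs from the gradient by an element of $\SN$.
\end{proof}

In the last Lemma of this Section, the absolute value takes values in an arbitrary ordered group.

\begin{lemma}\label{lem:diffval}
Let $A$ be a countable local differential domain. Suppose that its maximal ideal is differential, and is the only prime containing a given $h\neq0$ and all its derivatives. Then there is an algebraically closed valued differential field $E$, with valuation ring $\OO$, such that:
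\begin{enumerate}
\item[(a)] $|\partial_ie|\leq|e|$ for all $e\in E$;
\item[(b)] every value is the value of a constant;
\item[(c)] there is a local differential homomorphism $A\to\OO$ that does not kill $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
List the elements $f_1=h,f_2,\dots$ of the maximal ideal. For each $s\geq1$, apply Lemma \ref{lem:rankone} to $\Sigma_s=\{\partial^\alpha f_j: j\leq s,\ |\alpha|<s\}$, obtaining $\beta_s:A\to\OO_{C_s}$. Choose $\rho_s\in C_s$ with $|\rho_s|<1$ and $|\beta_s(f)|\leq|\rho_s|^s$ for $f\in\Sigma_s$.

Give $\OO_{C_s}[[x]]$ the multiplicative norm $\max_\alpha|c_\alpha||\rho_s|^{|\alpha|}$, and extend it to an algebraic closure $E_s$ of the fraction field. Its values are those of $C_s$, and $|\partial_ie|\leq|e/\rho_s|$ by Lemma \ref{lem:derivation}. The Taylor map
\[ \tau_s:A\to E_s,\qquad \tau_s(f)=\sum_\alpha\beta_s(\partial^\alpha f)\,x^\alpha/\alpha! \]
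is a differential homomorphism with $|\tau_sf|\leq1$ for all $f$, and $|\tau_sf_j|\leq|\rho_s|^s$ for $j\leq s$. Also $\tau_sh\neq0$, because $\ker\beta_s$ is not maximal.

Let $E$ be a non-principal ultraproduct of the $E_s$. Let $\OO$ consist of the sequences $(e_s)$ for which there is an integer $c$ with $|e_s|\leq|\rho_s|^{-c}$ for almost all $s$. This is a valuation ring containing $\partial_ie/e$ for every $e\neq0$, which gives (a). Property (b) is inherited from the $E_s$, and $(\tau_s)$ is the map in (c).
\end{proof}

\section{The symplectic geometry of specialisation}\label{sec:symp}

In this Section $A$ is any ring with $2n$ commuting derivations $D_1,\dots,D_{2n}$, and ``differential'' refers to all of them. Set
\[ \{f,g\}=\sum_{i=1}^n(D_{n+i}f\,D_ig-D_if\,D_{n+i}g). \]
For a prime $\fP$, let $\SN(\fP)\subset k(\fP)^{2n}$ be the span of the gradients of its elements. We call $\fP$ \textbf{involutive} if $\{\fP,\fP\}\subset\fP$. Equivalently, $\SN(\fP)$ is isotropic.

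Our goal is to show that coisotropic varieties survive specialisation, with no finiteness assumption on $A$.

\begin{proposition}\label{prop:special}
Let $\fP_0\subset\fM$ be primes of $A$, with $\fP_0$ involutive. There is an involutive prime $\fP$, with $\fP_0\subset\fP\subset\fM$, which contains every differential ideal contained in $\fM$.
\end{proposition}

\subsection{Taylor expansions}

A homomorphism $\beta:A\to k$ has a Taylor map
\[ \tau_\beta:A\to k[[z_1,\dots,z_{2n}]],\qquad \tau_\beta(f)=\sum_\alpha\beta(D^\alpha f)\,z^\alpha/\alpha!, \]
which intertwines $D_i$ and $\partial/\partial z_i$. Its kernel is the largest differential ideal contained in $\ker\beta$. For a prime $\fQ$, we write $\tau_\fQ$ for the Taylor map of $A\to k(\fQ)$.

Let $k$ be a field and $\fb\subset A$ an ideal. The dimension of $k[[z]]/(\tau_\beta\fb)$ is determined by the Hilbert--Samuel function, so it depends only on $\fQ=\ker\beta$. We denote it by $\dim_\fQ\fb$. For a prime $\Lambda\subset k[[z]]$, we write $\dim\Lambda$ for the dimension of the quotient.

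\begin{lemma}\label{lem:Taylor}
The following hold.
\begin{enumerate}
\item[(a)] The set of primes $\fQ$ with $\dim_\fQ\fb\geq e$ is Zariski closed.
\item[(b)] Let $\fP$ be a prime and $d=\dim\SN(\fP)$. Choose $F_1,\dots,F_d\in\fP$ with a $d\times d$ Jacobian minor $h\notin\fP$, where $h=1$ if $d=0$. If $\beta$ kills $\fP$ but not $h$, then $(\tau_\beta\fP)=(\tau_\beta F_1,\dots,\tau_\beta F_d)$. This ideal defines a smooth formal germ of codimension $d$.
\item[(c)] Let $\Lambda$ be a minimal prime over $(\tau_\beta\fb)$, and let $\beta'$ be the composite $A\to k[[z]]\to k(\Lambda)$. Then $(\tau_\Lambda\Lambda)$ is the radical of $(\tau_{\beta'}\fb)$, and $\dim_{\ker\beta'}\fb=\dim\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A Noetherian local ring has dimension at least $e$ if and only if, for every $s$, its quotient by the $s$th power of the maximal ideal has length at least $\binom{s-1+e}{e}$. Here each of these conditions bounds from above the rank of a matrix with entries in $A$.

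(b) By Cramer's rule, there are $2n-d$ independent combinations of the $D_i$, with coefficients in $A[1/h]$, that kill $F_1,\dots,F_d$. They preserve $\fP A[1/h]$, by the definition of $d$. Under $\tau_\beta$ they become vector fields spanning the tangent bundle of the smooth germ $\{\tau_\beta F_i=0\}$. For $F\in\fP$, all iterated derivatives of $\tau_\beta F$ along them vanish at the origin. So $\tau_\beta F$ vanishes on the germ.

(c) We have $\tau_\Lambda\tau_\beta=\tau_{\beta'}$. There are $u\notin\Lambda$ and $m$ with $u\Lambda^m\subset(\tau_\beta\fb)$, and $\tau_\Lambda u$ is a unit. Hence $(\tau_\Lambda\Lambda)^m\subset(\tau_{\beta'}\fb)\subset(\tau_\Lambda\Lambda)$. The Jacobian criterion for power series in characteristic zero \cite[Section 30]{Ma} says that $\dim\SN(\Lambda)$ is the height of $\Lambda$. By (b), applied to the ring $k[[z]]$, the ideal $(\tau_\Lambda\Lambda)$ is prime of dimension $\dim\Lambda$.
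\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Proposition \ref{prop:special}]
By Zorn's lemma, choose $\fP$ maximal among the involutive primes between $\fP_0$ and $\fM$. Take $d$, $F_i$, $h$ as in Lemma \ref{lem:Taylor}(b) and put $e=2n-d$. By parts (a) and (b) of that Lemma, $\dim_\fQ\fP\geq e$ for all $\fQ\supset\fP$. Consider the closed set
\[ \SC=\{\fQ:\ \dim_\fQ(\fP+(h))\geq e\}. \]

\emph{Step 1. Outside $\SC$.} Let $\beta:A\to k$ kill $\fP$, and let $\Lambda$ be a minimal prime over $(\tau_\beta\fP)$ with $\tau_\beta h\notin\Lambda$. Then $\beta'(h)\neq0$, so (b) and (c) give $(\tau_\Lambda\Lambda)=(\tau_{\beta'}F_1,\dots,\tau_{\beta'}F_d)$. Hence $\dim\Lambda=e$, and $\SN(\Lambda)$ is spanned by the gradients of the $F_i$. So $\Lambda$ is involutive.

If $\ker\beta\notin\SC$, this applies to any minimal prime of dimension at least $e$. Therefore:
\begin{equation}\label{eq:outside}
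\fP\subset\ker\beta\notin\SC\quad\Longrightarrow\quad\tau_\beta\fP\text{ lies in an involutive prime of }k[[z]].
\end{equation}
Suppose that $\fM\notin\SC$. Pulling back such a prime by $\tau_\fM$ gives an involutive prime between $\fP$ and $\fM$ that contains $\ker\tau_\fM$. It equals $\fP$ by maximality, and we are done. We now assume $\fM\in\SC$ and look for a contradiction.

\emph{Step 2. A generic point of $\SC$.} Choose $\fQ\subset\fM$ minimal in $\SC$. It contains $\fP$ and $h$, so it is not involutive. Pick $f_1,f_2\in\fQ$ with $\{f_1,f_2\}\notin\fQ$.

Take a component of dimension at least $e$ of the zero set of $\tau_\fQ(\fP+(h))$. It lies in the component of the zero set of $\tau_\fQ\fP$ given by some minimal prime $\Lambda$. We have $\tau_\fQ h\in\Lambda$: otherwise $\dim\Lambda=e$ by Step 1, and cutting by $\tau_\fQ h$ would lower the dimension. Let $\beta':A\to k(\Lambda)$ be the associated map. By (c), $\ker\beta'\in\SC$. As $\ker\beta'\subset\fQ$, minimality gives $\ker\beta'=\fQ$.

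Thus $\tau_\fQ f_i\in\Lambda$, and (c) gives $(\tau_{\beta'}f_i)^m\in(\tau_{\beta'}\fP)$ for some $m$. Modulo terms of degree at least $2m$, this is a linear condition, so it descends from $k(\Lambda)$ to $k(\fQ)$. We lift it to the local domain $B=A_\fQ/\fP A_\fQ$. Writing $\tau:A\to B[[z]]$ for the Taylor map, we get
\begin{equation}\label{eq:thin}
(\tau f_i)^m=G_i+H_i,\qquad G_i\in(\tau\fP),
\end{equation}
where the coefficients of $H_i$ in degree less than $2m$ lie in the maximal ideal of $B$.

\emph{Step 3. The contradiction.} Apply Lemma \ref{lem:rankone} to these coefficients and $h$. We obtain $\beta:B\to\OO_C$ whose kernel, seen in $A$, contains $\fP$ and is strictly contained in $\fQ$. It is therefore not in $\SC$. By \eqref{eq:outside}, $\tau_\beta\fP$ lies in an involutive prime of $C[[z]]$.

Choose $\rho\in C$ with $|\rho|<1$ such that $|\rho|^{2m}$ bounds the images of the same coefficients. Substitute $z=\rho w$. This sends $\OO_C[[z]]$ into the unit ball of $\T=C\langle w\rangle$, and our involutive prime contracts to an involutive prime $\fl\subset\T$. Put
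\[ \phi_i(w)=\rho^{-1}(\tau_\beta f_i)(\rho w), \]
and use the absolute value of Lemma \ref{lem:Cauchy}.

In \eqref{eq:thin}, $G_i$ maps into $\fl$, and $H_i$ maps to a series of norm at most $|\rho|^{2m}$. Hence $|\phi_i|\leq|\rho|$. So the gradients of $\phi_1$ and $\phi_2$, which have norm at most $1$, are within $|\rho|$ of the isotropic space $\SN(\fl)$. It follows that $|\{\phi_1,\phi_2\}|\leq|\rho|$.

On the other hand, $\{\phi_1,\phi_2\}=(\tau_\beta\{f_1,f_2\})(\rho w)$. The constant term of this series is a unit of $\OO_C$, and its other coefficients are at most $|\rho|$. So its absolute value is $1$, a contradiction.
\end{proof}

\section{Inverting the linearisation}\label{sec:invert}

We now prove Theorem \ref{thm:criterion}. Let $\SM$ be the left $R[\partial]$-module with generators $\sigma_1,\dots,\sigma_p$ and relations $P\sigma=0$. Let
\[ I=\{\delta\in R:\ \delta\sigma_j=0\text{ for all }j\}. \]
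Thus $\delta\in I$ if and only if $\delta\cdot\Id=QP$ for some $Q$. We must show that $I\not\subset\fq$.

For a differential field $K$ under $R$, put $\SM_K=K\otimes_R\SM$. This module is non-zero if and only if some extension of $K$ carries a singular multiplier. Indeed, if it is non-zero, we can take the fraction field of its symmetric algebra.

\subsection{The generic points of the support}

The next two Lemmas hold over any differential ring. In both, $\fp$ is a minimal prime over $I$. Then $\SM_\fp\neq0$, and every element of $\fp R_\fp$ is nilpotent modulo $IR_\fp$.

\begin{lemma}\label{lem:conormal}
For each $y\in\fp R_\fp$, the matrix $P(dy)$ has rank less than $p$ over $k(\fp)$.
\end{lemma}
\begin{proof}
Let $m\geq1$ be least with $y^m\sigma=0$ in $\SM_\fp$. Multiply the relation $P_l\sigma=0$ by $y^{m-1+d_l}$, and move this factor to the right of the derivatives. Every term in which it is differentiated fewer than $d_l$ times vanishes. What remains is a non-zero rational multiple of $P_l(dy)\,y^{m-1}\sigma$. If $P(dy)$ had rank $p$, it would be left invertible over $R_\fp$, giving $y^{m-1}\sigma=0$.
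\end{proof}

\begin{lemma}\label{lem:Levi}
If $\fp$ is differential, then $\SM_{k(\fp)}\neq0$.
\end{lemma}
\begin{proof}
Otherwise $\sigma=Z\sigma$ in $\SM_\fp$, for a matrix $Z$ of operators with coefficients in $\fp R_\fp$. Let $s\geq1$ bound its order. Write $Z^j$ with all coefficients on the right. Each coefficient is a sum of products of $j$ derivatives of coefficients of $Z$, of total order at most $sj$. In each product, at least $j/2$ factors have order at most $2s$. There are finitely many such factors, and they generate an ideal that is nilpotent modulo $IR_\fp$. So $\sigma=Z^j\sigma=0$ for large $j$, a contradiction.
\end{proof}

\subsection{Excluding coisotropic varieties}

We apply Section \ref{sec:symp} to $A=R[\xi]$, with the derivations $\partial_i$ and $\partial/\partial\xi_i$.

\begin{lemma}\label{lem:nocoiso}
Assume the hypotheses of Theorem \ref{thm:criterion}. If $\fP_0\subset R[\xi]$ is an involutive prime with $\fd\subset\fP_0$ and $\fP_0\cap R\subset\fq$, then $\fP_0$ contains $\xi_1,\dots,\xi_n$.
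\end{lemma}
\begin{proof}
Suppose not. The homogeneous elements of $\fP_0$ generate a prime with the same properties, so we may assume that $\fP_0$ is homogeneous. Projective morphisms are closed, so there is a prime $\fM\supset\fP_0$ with $\fM\cap R=\fq$ and $(\xi)\not\subset\fM$. Proposition \ref{prop:special} gives an involutive prime $\fP$ with $\fP_0+\fq R[\xi]\subset\fP\subset\fM$. The image $\bar\xi$ of $\xi$ in $k(\fP)^n$ is non-zero.

In $k(\fq)[\xi]$, the prime $\fP$ is generically cut out by $d$ equations with independent $\xi$-gradients. Write the Taylor variables as $z=(x,\zeta)$. By Lemma \ref{lem:Taylor}(b), after renumbering,
\[ (\tau_\fP\fP)=\big(\zeta_i-H_i(x,\zeta_{d+1},\dots,\zeta_n):\ i\leq d\big). \]
The brackets of these generators lie in the ideal and do not involve $\zeta_1,\dots,\zeta_d$, so they vanish. By Jacobi's theorem on systems in involution, the equations $\partial_i\psi=H_i(x,\partial_{d+1}\psi,\dots,\partial_n\psi)$ have a formal solution that vanishes on $x_1=\dots=x_d=0$. It satisfies $d\psi(0)=0$.

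The Taylor map embeds $k(\fq)$ in the differential field $\Frac k(\fP)[[x]]$. In this field, $\varphi=\bar\xi\cdot x+\psi$ is a characteristic phase, contrary to the hypothesis.
\end{proof}

\subsection{Limits of finite-dimensional modules}

Solutions of a flat connection either have a limit or oscillate rapidly. In the second case they produce a closed characteristic form.

\begin{lemma}\label{lem:connection}
Let $E\supset\OO$ satisfy (a) and (b) of Lemma \ref{lem:diffval}, with $E$ algebraically closed, and let $\kappa$ be the residue field. Let $R\to\OO$ be a differential homomorphism. Suppose that $\SM_E$ has a non-zero quotient $V$ of finite dimension over $E$. Then either $\SM_\kappa\neq0$, or there is a non-zero $\omega\in\kappa^n$ with $\partial_i\omega_j=\partial_j\omega_i$ at which $\fd$ vanishes.
\end{lemma}
\begin{proof}
Let $\fm$ be the maximal ideal of $\OO$. For each $i,j$, consider the relation of least order in $V$ of the form
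\[ \partial_i^m\sigma_j=a_1\partial_i^{m-1}\sigma_j+\dots+a_m\sigma_j. \]
Let $\lambda$ be the maximum of $1$ and all the values $|a_l|^{1/l}$, over all $i,j$. Choose a constant $\varepsilon$ with $|\varepsilon|=1/\lambda$, and put
\[ V^\circ=\sum_{\alpha,j}\OO\,(\varepsilon\partial)^\alpha\sigma_j. \]
We have $\varepsilon^la_l\in\OO$. So the relations above, with the Leibniz rule, lower the total order of any generator in which some $\alpha_i$ exceeds $\dim V$. Thus $V^\circ$ is finitely generated, and hence free. If $\lambda=1$, then $V^\circ/\fm V^\circ$ is a non-zero quotient of $\SM_\kappa$.

Assume $\lambda>1$. In a basis of $V^\circ$, let $B_i$ be the matrix of $\varepsilon\partial_i$. It has entries in $\OO$, and
\begin{equation}\label{eq:flat}
\varepsilon(\partial_iB_j-\partial_jB_i)+[B_i,B_j]=0.
\end{equation}
The reductions $\bar B_i$ commute. They make $V^\circ/\fm V^\circ$ a $\kappa[\xi]$-module, generated by the $\bar\sigma_j$, in which $P(\xi)\bar\sigma=0$. So $\fd$ vanishes at every joint eigenvalue of the $\bar B_i$.

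We claim that some joint eigenvalue $\omega$ is non-zero. Take $i,j$ attaining $\lambda$, and let $W$ be the span of the $\partial_i^l\sigma_j$. On the lattice with basis $(\varepsilon\partial_i)^l\sigma_j$, $l<m$, the operator $\varepsilon\partial_i$ reduces to a companion matrix that is not nilpotent. This lattice and $W\cap V^\circ$ have bases that differ by a diagonal matrix $c$. The two matrices of $\varepsilon\partial_i$ differ by conjugation and by the term $\varepsilon c^{-1}\partial_ic$, which has entries in $\fm$ by (a). So their characteristic polynomials agree modulo $\fm$. As $W\cap V^\circ$ is a direct summand of $V^\circ$, the claim follows.

Choose a rational combination $B$ of the $B_i$ whose reduction separates the joint eigenvalues. Factoring the characteristic polynomial of $B$ splits $V^\circ$ into two $B$-invariant summands with disjoint reduced spectra. We arrange that the first reduces to the generalised eigenspace of $\omega$. By \eqref{eq:flat}, $[B,B_j]$ is divisible by $\varepsilon$. Since the reduced spectra are disjoint, the off-diagonal blocks of $B_j$ are divisible by $\varepsilon$ too. This remains true for the matrix of $\varepsilon\partial_j$ in a basis adapted to the splitting.

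In that basis, take the trace of the first diagonal block of \eqref{eq:flat}. The commutator contributes a multiple of $\varepsilon^2$. Hence $\partial_i\tr B_j^{11}-\partial_j\tr B_i^{11}\in\fm$. Finally, $\tr B^{11}_j$ reduces to $\omega_j$ times the size of the block.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose that $I\subset\fq$, and let $\fp\subset\fq$ be a minimal prime over $I$.

First assume that $\fp$ is not differential. Then $N=\{dy\bmod\fp:\ y\in\fp R_\fp\}$ is a non-zero subspace of $k(\fp)^n$. Let $\fP_0\subset R[\xi]$ be the prime of all polynomials vanishing on it. It contains $\fd$, by Lemma \ref{lem:conormal}. After localising at $\fp$, it is generated by $\fp$ and the symbols of those derivations $\sum c_i\partial_i$ that preserve $\fp R_\fp$. These derivations are closed under commutators, so $\fP_0$ is involutive. This contradicts Lemma \ref{lem:nocoiso}.

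Hence $\fp$ is differential, and $\SM_{k(\fp)}\neq0$ by Lemma \ref{lem:Levi}. Using the chain condition, replace $\fp$ by a maximal differential prime inside $\fq$ with $\SM_{k(\fp)}\neq0$.

Gabber's theorem \cite{Ga} concerns a filtered $\Q$-algebra whose graded ring is commutative and Noetherian. It says that, for any finitely generated module, the radical of the annihilator of the associated graded module is closed under the Poisson bracket. The minimal primes of this radical are then involutive. We apply this to $\SM_{k(\fp)}$ over $k(\fp)[\partial]$. The annihilator contains $\fd$, so by Lemma \ref{lem:nocoiso} each of its minimal primes contains $(\xi)$. Thus $\SM_{k(\fp)}$ has finite dimension over $k(\fp)$.

Fix a basis of it. Choose $h\in R\setminus\fp$ such that the matrices of the $\partial_i$ and the coordinates of the $\sigma_j$ lie in $(R/\fp)[1/h]$, and one of these coordinates is a unit. Then $\SM_E$ has a non-zero finite-dimensional quotient whenever $R\to E$ is a differential homomorphism to a field that kills $\fp$ but not $h$. Since $\SM_{k(\fq)}=0$, we have $h\in\fq$.

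Let $\fq'\subset\fq$ be a minimal prime over $\fp$ and all the derivatives of $h$, including $h$. It is differential, and $\SM_{k(\fq')}=0$ by the maximality of $\fp$. Apply Lemma \ref{lem:diffval} to $R_{\fq'}/\fp R_{\fq'}$, and then Lemma \ref{lem:connection}. The residue field $\kappa$ extends $k(\fq')$, so $\SM_\kappa=0$. We therefore obtain a non-zero closed form $\omega\in\kappa^n$ at which $\fd$ vanishes.

Let $\fP_0$ be the kernel of the map $R[\xi]\to\kappa$ given by $\xi\mapsto\omega$. For $F\in\fP_0$, differentiating $F(\omega)=0$ gives
\[ (\partial_iF)(\omega)=-\sum_j\frac{\partial F}{\partial\xi_j}(\omega)\,\partial_i\omega_j. \]
The matrix $\partial_i\omega_j$ is symmetric, so $\fP_0$ is involutive. This contradicts Lemma \ref{lem:nocoiso}.
\end{proof}

\section{Local integrability}\label{sec:local}

We return to isometric immersions, with $q=s_n+1$. Up to a factor $-2$, the adjoint of $L_f$ is
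\[ P_0\sigma=\partial_i(\sigma^{ij}f_j)=(\partial_i\sigma^{ij})f_j+\sigma^{ij}f_{ij}, \]
acting on symmetric tensors $\sigma$. Taking adjoints in an identity $QP_0=\delta\cdot\Id$, with coefficients polynomial in the jets of $f$, shows that every jet with $\delta\neq0$ is microregular.

Let $\Q\{f\}$ be the polynomial ring in the derivatives of the components of $f$. Let $U$ be the matrix with columns $f_1,\dots,f_n,e_{n+1},\dots,e_q$, and set
\[ R=\Q\{f\}[1/\det U],\qquad P=U^{-1}P_0. \]
The first $n$ rows of $P$ have order $1$, and the others have order $0$. Write $T$ for the span of the $f_j$. A covector $\eta$ is \textbf{characteristic}, meaning that $P(\eta)$ has a kernel, if there is a symmetric $k\neq0$ with
\begin{equation}\label{eq:char}
k^{ij}\eta_j=0,\qquad k^{ij}f_{ij}\in T.
\end{equation}
The solutions $k$ form the annihilator of the image of the $s_n\times(s_n+1)$ matrix
\[ S(\eta):(\nu,w)\longmapsto2\nu\cdot f_{ij}-\eta_iw_j-\eta_jw_i,\qquad\nu\in T^\perp. \]
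The $2$-jet of an immersion is \textbf{non-degenerate} if some covector is not characteristic.

\subsection{Formal solutions}

\begin{lemma}\label{lem:formal}
Let $f$ be a formal immersion at $0$, over $\Q$ or $\R$, with non-degenerate $2$-jet.
\begin{enumerate}
\item[(a)] For each $m$, the map $j^{m+1}f\mapsto j^m\SD(f)$ is a submersion at $f$.
\item[(b)] If $\SD(f)=g+O(|x|^m)$ with $m\geq3$, there is a formal solution of $\SD(\tilde f)=g$ with $\tilde f=f+O(|x|^m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a variation $u$, put $W_i=f_i\cdot u$. Then
\begin{equation}\label{eq:L}
(L_fu)_{ij}=\partial_iW_j+\partial_jW_i-2f_{ij}\cdot u.
\end{equation}
Take $W$ homogeneous of degree $m+1$. Take the normal part $\nu$ of $u$ homogeneous of degree $m$, in a formal frame of $T^\perp$. The part of degree $m$ of $L_fu$ is then $-S(\partial)(\nu,W)$, with coefficients frozen at $0$.

This map is onto the homogeneous tensors of degree $m$. Indeed, an element of the kernel of its transpose is a polynomial $k(\eta)$ solving \eqref{eq:char}, and it vanishes on the dense set of non-characteristic $\eta$. Solving degree by degree gives (a). It also gives (b), because the quadratic error $\partial_iu\cdot\partial_ju$ has order $2m-2>m$.
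\end{proof}

Now consider
\[ b(x)=\Big((x_ix_j)_{i<j},\ \tfrac12|x|^2\Big)\in\R^{q-n},\qquad\Phi=\tfrac12\sum_{i<j}x_i^2x_j^2+\tfrac1{12}\sum_ix_i^4. \]
One checks that $\partial_ib\cdot\partial_jb=\partial_i\partial_j\Phi$. Hence $f=(x-\frac12\nabla\Phi,\ b)$ satisfies $\SD(f)=\Id+O(|x|^4)$.

At the origin, $k^{ij}f_{ij}\in T$ if and only if $k$ is diagonal and traceless. So a complex covector is characteristic if and only if two of its coordinates vanish. By Lemma \ref{lem:formal}(b), this $2$-jet extends to a formal solution $a$ of $\SD(a)=\Id$ with rational coefficients.

Let $R_a$ be the localisation of $R$ at the jet $a$. By Lemma \ref{lem:formal}(a), the derivatives of the entries of $\SD(f)-\Id$ have independent differentials at $a$. Those of order at most $m$ therefore generate a prime in the regular local ring of $(m+1)$-jets. Taking the union over $m$, they generate a differential prime of $R_a$. Let $\fq$ be its contraction to $R$, and let $K=k(\fq)$. We think of $K$ as the field of the generic flat immersion.

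\subsection{Infinitesimal bendings}

The ring $K[\partial]$ is an Ore domain, and $L=L_f$ has more columns than rows. So there is a non-zero column $N\in K[\partial]^q$ with $LN=0$. Let $m$ be its order and $N(\eta)\neq0$ its principal symbol.

\begin{lemma}\label{lem:bending}
Let $K'$ be a differential field extension of $K$.
\begin{enumerate}
\item[(a)] $N(\eta)\cdot N(\eta)\neq0$.
\item[(b)] If $\mu(\eta)$ is a linear form with values in $K'\otimes T^\perp$ and $\mu(\eta)\cdot N(\eta)=0$, then $\mu=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operators $W_i=f_i\cdot N$ satisfy $\partial_iW_j+\partial_jW_i=2f_{ij}\cdot N$, by \eqref{eq:L}. Since $\eta_iw_j+\eta_jw_i=0$ forces $w=0$, they have order at most $m-1$. Thus $N(\eta)$ is normal, and $(N(\eta),W(\eta))\in\ker S(\eta)$, where $W(\eta)$ is the symbol of order $m-1$.

At $a$, the characteristic covectors have codimension two. By semicontinuity of fibre dimension, their codimension over $K$ is at least two. So the maximal minors of $S(\eta)$ have no common factor, and their vector spans $\ker S(\eta)$ over $K(\eta)$.

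(a) Choose a basis of $T^\perp$ over $R_a/\fq R_a$. The $\nu$-part of the vector of minors is then defined over this ring. At $a$ it is a non-zero real polynomial vector, so its square is non-zero over $K$. And $N(\eta)$ is a non-zero multiple of it.

(b) The functional $(\nu,w)\mapsto\mu(\eta)\cdot\nu$ kills $\ker S(\eta)$. So it equals $t^{ij}(\eta)S_{ij}(\eta)$ for a unique symmetric tensor $t$ of rational functions. By Cramer's rule, the denominators of $t$ divide every maximal minor, so $t$ is polynomial. We have
\[ t^{ij}(\eta)\eta_j=0,\qquad2t^{ij}(\eta)f_{ij}\cdot\nu=\mu(\eta)\cdot\nu\quad\text{for all }\nu\in T^\perp. \]
The linear part $t^{ijl}\eta_l$ of $t$ satisfies the same equations. By the first, $t^{ijl}$ is skew in $j,l$. It is also symmetric in $i,j$, so it vanishes. The second equation then gives $\mu=0$, since $f_i\cdot f_j=\delta_{ij}$ in $K$ and the product on $T^\perp$ is non-degenerate.
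\end{proof}

We linearise using K\"ahler differentials, following \cite{Jo}. The space $\Omega_{K'/\Q}$ is a $K'[\partial]$-module, and the universal derivation $y\mapsto\dot y$ commutes with the $\partial_i$.

\begin{lemma}\label{lem:Kahler}
If a row $\Theta\in K'[\partial]^q$ satisfies $\Theta\dot f=0$ in $\Omega_{K'/\Q}$, then $\Theta N=0$.
\end{lemma}
\begin{proof}
In characteristic zero, $K'\otimes_K\Omega_{K/\Q}$ injects into $\Omega_{K'/\Q}$. By the description of $\fq$, it is the $K'[\partial]$-module generated by the components of $\dot f$, with relations $L\dot f=0$. So $\Theta=ZL$ for some $Z$, and $\Theta N=0$.
\end{proof}

\subsection{The second variation}

\begin{proposition}\label{prop:flat}
No differential field extension $K'$ of $K$ carries a singular multiplier or a characteristic phase.
\end{proposition}
\begin{proof}
Let $\sigma$ be a singular multiplier. Linearising $\partial_i(\sigma^{ij}f_j)=0$ gives
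\[ \partial_i(\dot\sigma^{ij}f_j)+\partial_i(\sigma^{ij}\partial_j\dot f)=0. \]
Apply the adjoint row $N^*$. It kills the first term, because $N^*P_0=0$. Lemma \ref{lem:Kahler} yields $N^*\partial_i\sigma^{ij}\partial_jN=0$. The principal symbol of this operator is $\pm\sigma^{ij}\eta_i\eta_j\,N(\eta)\cdot N(\eta)$, which is non-zero by Lemma \ref{lem:bending}(a). This is a contradiction.

Now let $\varphi$ be a characteristic phase, with derivatives $\varphi_i$. There are $k\neq0$ and $c^j$ with $k^{ij}\varphi_i=0$ and $k^{ij}f_{ij}=c^jf_j$. Linearising,
\[ \dot k^{ij}\varphi_i+k^{ij}\partial_i\dot\varphi=0,\qquad\dot k^{ij}f_{ij}+k^{ij}\partial_i\partial_j\dot f=\dot c^jf_j+c^j\partial_j\dot f. \]
For $(\nu,w)\in\ker S(d\varphi)$, take the product of the second equation with $\nu$ and use the first. This eliminates $\dot k$ and $\dot c$, and leaves
\[ E\dot f=Y\dot\varphi,\qquad E=\nu\cdot(k^{ij}\partial_i\partial_j-c^j\partial_j),\qquad Y=k^{ij}w_j\partial_i. \]
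The kernel of $S(d\varphi)$ has dimension at least two, and $\nu$ determines $w$. We thus have two such equations $E_r\dot f=Y_r\dot\varphi$, with $\nu_1$ and $\nu_2$ independent.

If some $Y_r$ is zero, then $E_rN=0$ by Lemma \ref{lem:Kahler}. Taking symbols gives $\nu_r\cdot N(\eta)=0$, which contradicts Lemma \ref{lem:bending}(b) with $\mu=\eta_1\nu_r$.

Otherwise, the Ore condition gives non-zero operators $Z_1,Z_2$, of equal order, with $Z_1Y_1+Z_2Y_2=0$. Then $(Z_1E_1+Z_2E_2)N=0$, again by Lemma \ref{lem:Kahler}. Take the terms of top order in both identities, and cancel $k^{ij}\eta_i\eta_j$. We get
\[ \big(Y_2(\eta)\nu_1-Y_1(\eta)\nu_2\big)\cdot N(\eta)=0, \]
which contradicts Lemma \ref{lem:bending}(b) as well.
\end{proof}

\subsection{The proof of Theorems \ref{thm:main} and \ref{thm:sheaf}}

\begin{proof}
By Theorem \ref{thm:criterion} and Proposition \ref{prop:flat}, after clearing powers of $\det U$, there is $\delta\in\Q\{f\}\setminus\fq$ with $QP_0=\delta\cdot\Id$ over $\Q\{f\}$. Choose $m\geq2$ such that $\delta$ depends only on the $m$-jet.

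Near $a$, the real $(m+1)$-jets with $j^m\SD(f)=j^m\Id$ form an analytic manifold, by Lemma \ref{lem:formal}(a). The local ring of this smooth rational point injects into its completion. So $\delta$ does not vanish identically on any neighbourhood of $a$ in that manifold. Choose a non-degenerate jet $a'$ in it with $\delta(a')\neq0$.

Let $g$ be a smooth metric, in coordinates with $g(0)=\Id$. Put $g^\lambda_{ij}(x)=g_{ij}(\lambda x)$. If $f$ is a microregular isometric immersion for $g^\lambda$, then $\lambda f(x/\lambda)$ is one for $g$. For small $\lambda>0$, the $m$-jet of $g^\lambda$ is close to that of $\Id$. Lemma \ref{lem:formal}(a), applied at $a'$, gives a non-degenerate $(m+1)$-jet with $\delta\neq0$ that solves $\SD(f)=g^\lambda$ to order $m$. By Lemma \ref{lem:formal}(b), its $m$-jet extends to a formal solution.

By Borel's lemma, this formal solution is the Taylor series of a smooth map $f^0$. On a small ball we have $\delta(j^mf^0)\neq0$. The error $e=g^\lambda-\SD(f^0)$ vanishes to infinite order at $0$. So, for a cut-off function $\chi$ equal to $1$ near $0$, the tensors $\chi(x/r)e$ tend to zero in $C^\infty$ as $r\to0$, with supports in a fixed compact set.

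By Proposition \ref{prop:Nash}, for small $r$ there is a smooth $f$ with $\delta(j^mf)\neq0$ and
\[ \SD(f)=\SD(f^0)+\chi(x/r)e. \]
Near $0$, this is a microregular isometric embedding for $g^\lambda$. Microflexibility was established in Section \ref{sec:setup}.
\end{proof}

\section{Transversality and generic maps}\label{sec:Thom}

It remains to show that a generic map avoids all non-microregular jets. In this Section, jets have complex coefficients.

\subsection{Degenerate second fundamental forms}

\begin{lemma}\label{lem:degenerate}
The $2$-jets that are degenerate, or are not jets of immersions, have codimension greater than $n$.
\end{lemma}
\begin{proof}
The non-immersions have codimension $q-n+1>n$. For an immersion, degeneracy depends only on the linear map $H:k\mapsto k^{ij}f_{ij}\bmod T$. This is an arbitrary map from a space of dimension $s_n$ to one of dimension $s_n-n+1$.

The non-surjective $H$ form an irreducible variety of codimension $n$. It contains a non-degenerate map, namely one whose kernel consists of the diagonal matrices. So its degenerate part has codimension greater than $n$.

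If $H$ is surjective, its kernel $\mathcal K$ is an arbitrary subspace of dimension $n-1$, and we may count conditions on a basis of $\mathcal K$. Degeneracy means that the kernels of the non-zero matrices in $\mathcal K$ cover $\C^n$. Then, for some $c$, the matrices of corank at least $c$ form a subvariety of dimension at least $n-c$ in $\mathbb P(\mathcal K)=\mathbb P^{n-2}$. Necessarily $2\leq c\leq n-1$.

This subvariety meets every $\mathbb P^{c-2}$. So each group of $c-1$ basis vectors has a non-trivial combination of corank at least $c$. The number of conditions that this imposes on the group is at least
\[ \tfrac12c(c+1)-(c-2)>2(c-1). \]
There are $r=\lfloor(n-1)/(c-1)\rfloor\geq1$ disjoint groups, and $2r(c-1)\geq(r+1)(c-1)\geq n$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:generic}}

\begin{proof}
Work in a chart. Let $I\subset\C\{f\}$ be the ideal of all $\delta$ with $\delta\cdot\Id=QP_0$ for some $Q$. It is non-zero by Section \ref{sec:local}, and it is invariant under the affine group of $\C^q$. Taking real and imaginary parts shows that real jets outside its zero set are microregular. Let $R_m$ be the ring of polynomials in the $m$-jet. We claim that $I\cap R_m$ has height greater than $n$ for some $m$.

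Suppose not. The heights are non-decreasing, so they are eventually equal to some $c\leq n$. From then on, each prime of height $c$ over $I\cap R_{m+1}$ is extended from one of the finitely many such primes over $I\cap R_m$. Hence $I$ has a minimal prime $\fp$ that is extended from a prime of height $c$ in some $R_m$. Take $m$ least with this property. By Lemma \ref{lem:degenerate}, the generic $2$-jet in the zero set of $\fp$ is a non-degenerate jet of an immersion. After permuting the coordinates of $\C^q$, we have $\det U\notin\fp$.

If $m\leq1$, the zero set of $I$ contains all jets over some immersive $1$-jet. By affine invariance it contains all jets of immersions, which contradicts $I\neq0$.

If $m\geq2$, there is $F\in\fp\cap R_m$ whose partial derivative in some variable of order $m$ is not in $\fp$. Otherwise $\fp$ would be extended from $R_{m-1}$. Modulo $\fp$, the $\partial_iF$ are affine functions of the variables of order $m+1$. Their linear parts are independent, because the product of a non-zero linear form in $\eta$ with the symbol of $F$ is non-zero. So the $\partial_iF$ are algebraically independent over the fraction field of $R_m/(\fp\cap R_m)$, which contains the $2$-jet. But $dF$ is characteristic, by Lemma \ref{lem:conormal}. Hence every covector is characteristic, a contradiction. This proves the claim.

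In each chart, the non-microregular jets therefore lie over an algebraic subset of some $J^m$ of codimension greater than $n$. Cover $M$ by finitely many charts. By Thom transversality, the maps that avoid these subsets are dense. Microregular maps form an open set because $M$ is compact. The last claim of the Theorem follows from Proposition \ref{prop:Nash}.
\end{proof}

\end{document}
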